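# Wiener's criterion for Hörmander operators and for parabolic and kinetic equations with measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Wiener's criterion, in the form found by Evans and Gariepy for the heat equation, for every Hörmander operator $X_0+\frac12\sum X_j^2$ in dimension at least two. We also prove it for divergence-form parabolic and kinetic Fokker–Planck operators with bounded measurable coefficients. The open set is arbitrary. The criterion follows from a two-sided estimate of hitting probabilities, and it comes with a modulus of continuity at the boundary. The proof uses interior Hölder estimates and the doubling of the capacity of balls. It needs no Harnack inequality and no formula or pointwise lower bound for the fundamental solution.

## 1. Introduction

Let $Z$ be the diffusion generated by an operator $L$, let $U$ be open, and let $\tau=\inf\{t>0:Z_t\notin U\}$, with $\tau=\infty$ if $Z$ explodes first. The generalized solution of the Dirichlet problem with data $\varphi$ is
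$$H\varphi(x)=\mathbf E_x[\varphi(Z_\tau);\ \tau<\infty].$$
It agrees with the Perron solution (Section 7). A point $o\in\partial U$ is *regular* if $H\varphi(x)\to\varphi(o)$ as $U\ni x\to o$, for every bounded continuous $\varphi$.

Földes and Herzog [FH] prove classical solvability of hypoelliptic boundary value problems under the hypothesis that the process leaves at once from every boundary point. Deciding which points have this property is described in [CFH] as a long-standing open question. We answer it by a Wiener test.

### Previous results

For elliptic operators, regular points are characterized by Wiener's series of capacities [Wi, LSW]. The same holds for sums of squares of vector fields [NS]. In these cases the level sets of the Green function are comparable to metric balls. This fails when a drift or a time derivative is essential, and much less is known.

* **Exact Wiener tests.** The test for the heat equation is due to Evans and Gariepy [EG], after Lanconelli [La] proved necessity. It was extended to smooth and to $C^1$-Dini uniformly parabolic coefficients [GL, FGL], and to the heat operator of the Heisenberg group [GS]. Garofalo [Ga] has recently proved it for Kolmogorov operators with constant diffusion matrix and linear drift, and announces a companion paper on smooth diffusion coefficients.
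* **Tests of Landis type.** For homogeneous Kolmogorov operators [KLT] and a class of evolutive Hörmander operators [TU], regularity is characterized by series of potentials in place of capacities.
* **Measurable coefficients.** For uniformly parabolic equations the best results are those of Jung, Kim and Lee [JKL], improving [LTU]. Their sufficient condition uses the exponent of the Gaussian lower bound, and their necessary condition uses that of the upper bound. In general the two conditions differ.
* **General Hörmander operators with drift.** Barrier, cone and control-theoretic conditions are known [Bo, Ko, CFH]. For kinetic diffusions with smooth coefficients in $C^{3,1}$ domains, Ramil and Rousset [RR] classify the boundary points.

### Results

We treat three classes of operators.

**(I)** $L=X_0+\frac12\sum_{j=1}^qX_j^2$ on an open subset of $\mathbb R^n$, $n\ge2$. The vector fields are smooth, and $X_0,\dots,X_q$ together with their iterated brackets span $\mathbb R^n$ at every point.

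**(II)** $L=\operatorname{div}_x(\mathbf A(t,x)\nabla_x)-\partial_t$ on $\mathbb R^{1+n}$, $n\ge1$.

**(III)** $L=\operatorname{div}_v(\mathbf A(t,x,v)\nabla_v)-v\cdot\nabla_x-\partial_t$ on $\mathbb R^{1+2n}$, $n\ge1$.

The matrix $\mathbf A$ is real, measurable, bounded and uniformly elliptic, and in (III) it is symmetric. Class (I) contains both stationary and evolution operators.

In class (I) we work near an arbitrary point. There $D$ is a sufficiently small Euclidean ball around the point, and $\Omega\Subset D$ is a sufficiently small open neighbourhood of it. In classes (II) and (III), $D=\Omega$ is the whole space. Let $G$ be the Green function of $L$ in $D$, so that $G(x,y)\,dy$ is the expected occupation measure of $Z$ started at $x$ and killed on leaving $D$. In (II) and (III) it is the fundamental solution.

Put $G\mu(x)=\int G(x,y)\,\mu(dy)$ and, for Borel sets $A$,
$$\operatorname{cap}A=\sup\{\mu(D):\ \mu\ge0\text{ has compact support in }A,\ G\mu\le1\}.$$
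For $o\in\Omega$ and a Borel set $E\subset\Omega$, define
$$w_E(\lambda)=\operatorname{cap}\{y\in E\setminus\{o\}:G(o,y)>\lambda\},\qquad W(E)=\int_0^\infty w_E(\lambda)\,d\lambda .$$
Let $T_E=\inf\{t>0:Z_t\in E\}$ for the killed process. The constants $c,C>0$ below do not depend on $o$ or $E$. In classes (II) and (III) they depend only on $n$ and the ellipticity bounds.

**Theorem 1 (Wiener's criterion).** *In each of the three classes, the following are equivalent.*

(a) $\mathbf P_o(T_E=0)=1$.

(b) $\int_1^\infty w_E(\lambda)\,d\lambda=\infty$.

(c) $\sum_{k\ge0}2^k\operatorname{cap}\{y\in E\setminus\{o\}:\ 2^k\le G(o,y)\le2^{k+1}\}=\infty$.

*If $U$ is any open set, $o\in\partial U\cap\Omega$ and $E=\Omega\setminus U$, they are also equivalent to*

(d) *$o$ is regular for $U$.*

The choice $E=\Omega\setminus\overline U$ characterizes the notion of regular point used in [FH].

**Theorem 2 (hitting probabilities).** *In each of the three classes,*
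$$c\min\{1,W(E)\}\le\mathbf P_o(T_E<\infty)\le C\,W(E).$$

For the last theorem we need the control distance. In class (I), $d(x,y)$ is the infimum of the $\delta>0$ for which an absolutely continuous path $\gamma:[0,1]\to D$ joins $x$ to $y$ with
$$\dot\gamma=b_0\,\delta^2X_0+\sum_{j\ge1}b_j\,\delta X_j,\qquad \sum_{j\ge0} b_j(s)^2\le1 .$$
In (II) and (III), $d$ is the distance of the model operator with $\mathbf A=\frac12 I$. Let $B(x,r)$ denote the open $d$-balls, and set
$$\kappa(r)=\operatorname{cap}B(o,r),\qquad \sigma_R=\inf\{t\ge0:d(o,Z_t)\ge R\},\qquad S(r,R)=\int_{1/\kappa(R)}^{1/\kappa(r)}w_E(\lambda)\,d\lambda .$$

**Theorem 3 (modulus of continuity).** *Let $0<r<R<\operatorname{diam}\Omega$, $B(o,2R)\subset\Omega$ and $d(o,x)\le r$. Then*
$$\mathbf P_x(T_E\ge\sigma_R)\le Ce^{-cS(r,R)}.$$
*In particular, if $E=\Omega\setminus U$, $o\in\partial U$ and $x\in U$, then*
$$|H\varphi(x)-\varphi(o)|\le\sup_{\partial U\cap B(o,R)}|\varphi-\varphi(o)|+C\|\varphi\|_\infty e^{-cS(r,R)}.$$

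For the Laplacian in dimension at least three this is Maz'ya's estimate [Ma]. For the heat equation an estimate of this type was obtained only recently [Ki].

**Remark.** The test does not depend on the localization. Suppose $\Gamma$ is a kernel with $G\le\Gamma\le G+M$ whenever the second variable lies in $\Omega$, where $G$ is extended by zero. A global Green function that is bounded away from the diagonal has this property, by the strong Markov property. The levels of $\Gamma$ and $G$ differ by at most $M$, and their capacities on $\Omega$ differ by at most the factor $1+M\operatorname{cap}\Omega$. So (b) is unchanged. In particular, Theorem 1 contains the criteria of [EG, GS, Ga].

### Method

The proofs in [EG, GL, Ga] rest on a strong Harnack inequality on level sets, built from detailed knowledge of the kernel. Such knowledge is not available here. For instance, the kernel of $\partial_v^2+v^2\partial_x-\partial_t$ vanishes on a half-plane in every time slice.

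We replace that inequality by Lemma 6. It says that if $G\mu\le1$ and $\mu$ is carried by $\{G(o,\cdot)\le\delta\,G(o,z)\}$, then
$$G\mu(z)\le G\mu(o)+C\delta^\beta,$$
however close $z$ is to the support of $\mu$. The idea is that if $G(o,\cdot)$ drops sharply near $z$, then the Hölder estimate forces its supremum to grow like a power at all larger scales around $z$. This growth makes a sum over infinitely many scales converge.

Two other ideas are borrowed. The splitting of an equilibrium measure along a level set follows [EG]. The point selection in Lemma 5 is the standard device from the Krylov–Safonov proof of Harnack's inequality.

Sections 2–4 prove the theorems under abstract hypotheses. Sections 5 and 6 verify these hypotheses.

## 2. The abstract setting

Let $(D,d)$ be a locally compact separable metric space, and let $m$ be a Radon measure with full support. We use the terminology of [BG].

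**(A)** There are standard Markov processes $Z,\hat Z$ on $D$ and a measurable kernel $G:D\times D\to[0,\infty]$ with these properties.

* $G(\cdot,y)$ is excessive for $Z$, and $G(x,\cdot)$ is excessive for $\hat Z$.
* The expected occupation measures of $Z$ from $x$ and of $\hat Z$ from $y$ are $G(x,\cdot)\,m$ and $G(\cdot,y)\,m$.
* Write $\hat G\mu(y)=\int G(x,y)\,\mu(dx)$, $Gf=G(fm)$ and $\hat Gf=\hat G(fm)$. For $f\in C_c(D)$, both $Gf$ and $\hat Gf$ are bounded and continuous.
* $G(x,\cdot)$ is finite and continuous on $D\setminus\{x\}$.
* The paths of $Z$ are continuous, and they tend to the point at infinity of $D$ at the lifetime, which may be infinite.

Define capacity as in Section 1. Fix an open set $\Omega\subset D$ and put $R_0=\operatorname{diam}\Omega\in(0,\infty]$. Call $B(x,r)$ *admissible* if $d(x,\Omega)<5R_0$ and $r<5R_0$. We assume that admissible balls are relatively compact, and that there are $C_0\ge2$ and $\alpha\in(0,1]$ such that the following hold for every admissible ball.

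**(H)** If $\mu$ is a finite measure with compact support and $\mu(B(x,r))=0$, then both $v=G\mu$ and $v=\hat G\mu$ satisfy
$$|v(y)-v(x)|\le C_0\Big(\frac{d(x,y)}r\Big)^\alpha\sup_{B(x,r)}v,\qquad y\in B(x,r).$$

**(C)** $\operatorname{cap}B(x,r)\le C_0\operatorname{cap}B(x,r/2)$, and $\operatorname{cap}B(x,s)\to0$ as $s\to0$.

All balls used in Sections 3 and 4 are admissible, and the constants there depend only on $C_0$ and $\alpha$. With $N=\log_2C_0$, hypothesis (C) gives
$$\operatorname{cap}B(x,R)\le C_0(R/r)^N\operatorname{cap}B(x,r),\qquad r\le R.\tag{2.1}$$

By inner regularity of measures, $G\mu\le1$ implies $\mu(A)\le\operatorname{cap}A$ for every Borel set $A$. Hence capacity is countably subadditive. Evaluating potentials at $o$ gives
$$w_E(\lambda)\le1/\lambda.\tag{2.2}$$
Nonempty open sets have positive capacity, because $Gf$ is bounded for $f\in C_c(D)$.

Write $u_A(x)=\mathbf P_x(T_A<\infty)$. The functions $u_A$ and $G\mu$ are excessive. If $v$ is excessive, then $t\mapsto v(Z_t)$ is almost surely right continuous, and $\mathbf E_x[v(Z_T);T<\infty]\le v(x)$ for stopping times $T$ [BG, §II.2]. It follows that
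$$v\ge\big(\inf_Vv\big)\,u_V\qquad\text{for every open set }V.\tag{2.3}$$
Since $Z$ spends no time in $m$-null sets, right continuity at $t=0$ also gives:

**(F)** An equality or inequality between excessive or continuous functions that holds $m$-a.e. on an open set holds everywhere on that set.

The same facts hold for $\hat Z$. The next lemma is classical. Its first three parts use only (A).

**Lemma 4.**

1. *If $V$ is open and relatively compact, then $u_V=G\mu_V$ for a finite measure $\mu_V$ on $\overline V$. Likewise $\hat u_V=\hat G\hat\mu_V$.*
2. *If $G\nu\ge1$ on an open set $V$, then $\operatorname{cap}V\le\nu(D)$. In particular, $\mu_V(D)\ge\operatorname{cap}V$.*
3. *If $K$ is compact, there is a measure $\mu_K$ on $K$ with $G\mu_K\le1$ such that, for $x\notin K$,*
$$u_K(x)=G\mu_K(x)=\inf\{u_V(x):V\supset K\text{ open}\}.$$
4. *If $o\in\Omega$, then $m(\{o\})=0$ and $u_{\{o\}}\equiv0$.*

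*Proof.* We use the identity $\int f\,G\mu\,dm=\int\hat Gf\,d\mu$ for $0\le f\in C_c(D)$. If $f>0$ on a compact set, then $\hat Gf$ is bounded below there. So the measures on that set with $G\mu\le1$ have bounded mass. By the same identity and (F), their weak limits also satisfy $G\mu\le1$.

(1) Let $A_t=\int_0^t1_V(Z_s)\,ds$ and $v_k(x)=\mathbf E_xe^{-kA_\infty}$. Since $A_\infty<\infty$ almost surely,
$$1-e^{-kA_\infty}=\int_0^\infty k1_V(Z_t)\,e^{-k(A_\infty-A_t)}\,dt .$$
The Markov property gives $1-v_k=G(k1_Vv_k)$. This increases to $\mathbf P_x(A_\infty>0)=u_V(x)$. A weak limit point $\mu_V$ of the measures $k1_Vv_k\,m$ satisfies $G\mu_V=u_V$ almost everywhere, hence everywhere. The proof for $\hat Z$ is the same.

(2) Let $G\mu\le1$, where $\mu$ has compact support in $V$. Choose an open set $V'$ with $\operatorname{supp}\mu\subset V'\Subset V$. Then
$$\mu(D)=\int\hat u_{V'}\,d\mu=\int G\mu\,d\hat\mu_{V'}\le\int G\nu\,d\hat\mu_{V'}=\int\hat u_{V'}\,d\nu\le\nu(D).$$

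(3) Let $V_k$ be decreasing relatively compact neighbourhoods of $K$ with $\bigcap\overline{V_k}=K$. A path visits $\overline{V_1}$ on a compact set of times. So a path that meets every $V_k$ meets $K$, and $u_{V_k}(x)\downarrow u_K(x)$ for $x\notin K$. Let $\mu_K$ be a weak limit point of $\mu_{V_k}$, and use the continuity of $G(x,\cdot)$ near $K$.

(4) By (C), $\operatorname{cap}\{o\}=0$. Hence $m(\{o\})=0$, and (3) gives $u_{\{o\}}(x)=0$ for $x\ne o$. Since $\mathbf P_o(Z_t=o)=0$ for almost every $t$, the Markov property gives $u_{\{o\}}(o)=0$. ∎

## 3. The main estimate

Fix $o\in\Omega$ and write $g=G(o,\cdot)=\hat G\delta_o$.

**Lemma 5.** *If $z\in\Omega$ and $0<s\le d(o,z)/3$, then*
$$u_{B(z,2s)}(o)\ge c\,\operatorname{cap}B(z,s)\,\sup_{B(z,s)}g.\tag{3.1}$$
*Consequently, for distinct $x,y\in\Omega$,*
$$G(x,y)\le\frac C{\operatorname{cap}B(x,d(x,y))}.\tag{3.2}$$

*Proof.* Let $M=\sup_{B(z,s)}g$. We may assume $M>0$. The continuous function $(2s-d(z,y))^Ng(y)$ attains its maximum over $\{d(z,y)\le2s\}$ at some point $y_0$. Put $\ell=s-d(z,y_0)/2\in(0,s]$. Maximality gives
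$$(2\ell)^Ng(y_0)\ge s^NM,\qquad g\le2^Ng(y_0)\ \text{ on }B(y_0,\ell)\subset B(z,2s).$$
By (H), there is a constant $\varepsilon\in(0,1)$ such that $g\ge g(y_0)/2$ on the closure of $B'=B(y_0,\varepsilon\ell)$. Since $B(z,s)\subset B(y_0,3s)$, Lemma 4 and (2.1) give
$$u_{B(z,2s)}(o)\ge u_{B'}(o)=\int g\,d\mu_{B'}\ge\tfrac12g(y_0)\operatorname{cap}B'\ge c\,g(y_0)\,(\ell/s)^N\operatorname{cap}B(z,s).$$
This proves (3.1).

For (3.2), take $o=x$, $z=y$ and $s=d(x,y)/3$. Use that the left side of (3.1) is at most $1$, and that $B(x,3s)\subset B(y,6s)$. ∎

**Lemma 6.** *Let $z\in\Omega\setminus\{o\}$ with $g(z)>0$, and let $0<\delta\le\frac12$. Let $\mu$ be a measure on a compact set $K\subset\Omega\setminus\{o\}$ such that*
$$G\mu\le1\ \text{ on }D,\qquad g\le\delta\,g(z)\ \text{ on }K .$$
*Then*
$$G\mu(z)\le G\mu(o)+C\delta^\beta,\qquad\text{where }\beta=\frac\alpha{N+2\alpha}.$$

*Proof.* We may assume $K\neq\emptyset$. Put $r=d(o,z)$ and $\rho=d(z,K)>0$.

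*Step 1: growth of $g$ around $z$.* We claim that
$$\sup_{B(z,s)}g\ge\frac1{2C_0}\Big(\frac s\rho\Big)^\alpha g(z),\qquad0<s\le r/3.\tag{3.3}$$
This is trivial for $s\le\rho$. For $s>\rho$, take $y\in K$ with $d(z,y)=\rho$. Then (H) gives
$$\tfrac12g(z)\le g(z)-g(y)\le C_0(\rho/s)^\alpha\sup_{B(z,s)}g .$$

*Step 2: decomposition.* For $j\ge0$, set
$$r_j=2^j\rho,\qquad\theta_j=\tfrac14\big(\delta\,2^{-j\alpha}\big)^{1/(N+2\alpha)},\qquad s_j=\theta_jr_j .$$
Then $\theta_j<\frac14$ and $s_j\to\infty$. Let $J\ge0$ be the first index with $s_J>r/3$. Write
$$\mu=\sum_{0\le j<J}\mu_j+\mu',$$
where $\mu_j$ is the restriction of $\mu$ to $\{r_j\le d(z,\cdot)<2r_j\}$ and $\mu'$ is its restriction to $\{d(z,\cdot)\ge r_J\}$. We need only consider the nonzero pieces. Their inner radii are at most $R_0$, so the balls below are admissible. Each piece has potential at most $1$.

*Step 3: the pieces with $j<J$.* Let $a_j=\inf_{B(z,2s_j)}G\mu_j$. By (2.3), (3.1) and (3.3),
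$$G\mu_j(o)\ge a_j\,u_{B(z,2s_j)}(o)\ge c\,a_j\,(\theta_j2^j)^\alpha\,g(z)\operatorname{cap}B(z,s_j).$$
On the other hand, by (2.1),
$$G\mu_j(o)=\int g\,d\mu_j\le\delta\,g(z)\operatorname{cap}B(z,2r_j)\le C\delta\,\theta_j^{-N}g(z)\operatorname{cap}B(z,s_j).$$
Comparing the two bounds and using the definition of $\theta_j$, we obtain
$$a_j\le C\delta\,2^{-j\alpha}\,\theta_j^{-N-\alpha}\le C\theta_j^\alpha .$$
The measure $\mu_j$ does not charge $B(z,r_j)$. So (H) gives
$$G\mu_j(z)\le a_j+C_0(2\theta_j)^\alpha\le C\theta_j^\alpha .$$

*Step 4: the remainder.* We have $d(o,z)=r<3\theta_Jr_J<r_J$, and $\mu'$ does not charge $B(z,r_J)$. So (H) gives
$$G\mu'(z)\le G\mu'(o)+C_0(3\theta_J)^\alpha .$$

Adding the pieces,
$$G\mu(z)\le G\mu(o)+C\sum_{j\ge0}\theta_j^\alpha\le G\mu(o)+C\delta^\beta.\qquad∎$$

## 4. Proofs of the theorems under (A), (H) and (C)

### Proof of Theorem 2

We first reduce to compact sets. Taking suprema over compact $K\subset E\setminus\{o\}$, we have
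$$u_E(o)=\sup_Ku_K(o),\qquad W(E)=\sup_KW(K).\tag{4.1}$$
The first identity follows from Lemma 4(4) and Hunt's theorem that hitting times of Borel sets are approximated by those of compact subsets [BG, §I.10]. For the second, the definition of capacity lets us choose increasing compact sets $K_i$ with $w_{K_i}(\lambda)\uparrow w_E(\lambda)$ for all rational $\lambda>0$. By monotonicity in $\lambda$, the convergence holds almost everywhere.

Let $K\subset\Omega\setminus\{o\}$ be compact. The upper bound is immediate:
$$u_K(o)=\int g\,d\mu_K=\int_0^\infty\mu_K(g>\lambda)\,d\lambda\le W(K).$$
For the lower bound it suffices to find a constant $C_1$ such that
$$u_K(o)<\tfrac14\quad\Longrightarrow\quad W(K)\le C_1u_K(o).\tag{4.2}$$

Fix $\delta$ so that the error term in Lemma 6 is at most $\frac14$. Let $V\supset K$ be open, with compact closure in $\Omega\setminus\{o\}$ and $u_V(o)\le\frac14$. Given $\lambda>0$, write $\mu_V=\nu_1+\nu_2$, where $\nu_1$ and $\nu_2$ are its restrictions to $\{g>\delta\lambda\}$ and $\{g\le\delta\lambda\}$.

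Let $z$ lie in the open set $V\cap\{g>\lambda\}$. Lemma 6 gives
$$G\nu_2(z)\le G\nu_2(o)+\tfrac14\le\tfrac12 .$$
Since $G\mu_V(z)=1$, it follows that $G\nu_1(z)\ge\frac12$. By Lemma 4(2),
$$w_K(\lambda)\le\operatorname{cap}\big(V\cap\{g>\lambda\}\big)\le2\mu_V(g>\delta\lambda).$$
Integrating in $\lambda$ gives
$$W(K)\le\frac2\delta\int g\,d\mu_V=\frac2\delta\,u_V(o).$$
Letting $V\downarrow K$ proves (4.2) with $C_1=2/\delta$. ∎

### Proof of Theorem 3

By (2.2) and (2.1),
$$S(r,R)\le\log\frac{\kappa(R)}{\kappa(r)}\le\log C_0+N\log\frac Rr.\tag{4.3}$$

**Claim.** *There is a constant $\Lambda$ such that $S(r,R)\ge\Lambda$ implies $\mathbf P_x(T_E<\sigma_R)\ge\frac18$ whenever $d(o,x)\le r$.*

By (3.2) and (2.1), there is a constant $C_2\ge1$ such that
$$G(y,y')\le\frac{C_2}{\kappa(R)}\qquad\text{if }y'\in\Omega,\ d(o,y)\le R,\ d(y,y')\ge R/2.\tag{4.4}$$
Put $a=16C_2/\kappa(R)$, and fix $\Theta\ge2$ with $C_0\Theta^{-\alpha}\le\frac1{16}$. If $\Lambda$ is large, (4.3) forces $\Theta r<R$ and $a<1/\kappa(r)$. Let
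$$F=\{y\in E:\ d(o,y)\ge\Theta r,\ g(y)>a\}.$$
By (4.4) with $y=o$, we have $F\subset B(o,R/2)$.

For $\lambda\ge a$, subadditivity gives $w_F(\lambda)\ge w_E(\lambda)-\kappa(\Theta r)$. Integrating over $[a,1/\kappa(r)]$ and using (2.2) and (2.1),
$$W(F)\ge\Lambda-\log(16C_2)-C_0\Theta^N .$$
Choose $\Lambda$ so large that this exceeds $C_1$. By (4.1) and (4.2), some compact set $K\subset F$ has $u_K(o)\ge\frac14$. Applying (H) to $G\mu_K$ in $B(o,\Theta r)$ gives $u_K(x)\ge\frac3{16}$.

Since $g>a$ on $K$, we have $\mu_K(D)\le1/a$. So (4.4) gives $u_K(y)\le\frac1{16}$ when $d(o,y)=R$. By the strong Markov property at $\sigma_R$,
$$\tfrac3{16}\le u_K(x)\le\mathbf P_x(T_K<\sigma_R)+\tfrac1{16}.$$
This proves the claim.

Now put $\rho_0=r$. Let $\rho_{i+1}$ be the smallest radius of the form $2^j\rho_i\le R$ with $S(\rho_i,\rho_{i+1})\ge\Lambda$, as long as one exists. Let $\rho_M$ be the last radius obtained. Doubling a radius adds at most $\log C_0$ to $S$. Hence each $S(\rho_i,\rho_{i+1})$, and also $S(\rho_M,R)$, is at most $\Lambda+\log C_0$. Therefore
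$$M+1\ge\frac{S(r,R)}{\Lambda+\log C_0}.$$
The claim and the strong Markov property at the times $\sigma_{\rho_i}$ give $\mathbf P_x(T_E\ge\sigma_R)\le(7/8)^M$. This proves the first estimate.

The second estimate follows because $Z_\tau\in\partial U\cap B(o,R)$ on the event $\{T_E<\sigma_R\}$. ∎

### Proof of Theorem 1

*Equivalence of (b) and (c).* Let $c_k$ be the capacity in the $k$-th term of (c). Then $c_k\le w_E(\lambda)$ for $\lambda<2^k$. By subadditivity, for $\lambda\ge1$,
$$w_E(\lambda)\le\sum_{k\ge0:\ 2^{k+1}>\lambda}c_k.$$
Integrating these inequalities gives the equivalence.

*Suppose (b) holds.* Since $\kappa(r)\to0$, we have $S(r,R)\to\infty$ as $r\to0$, for every small $R$. Theorem 3 gives (d). It also gives $\mathbf P_o(T_E<\sigma_R)=1$. By Lemma 4(4), $\sigma_R\downarrow0$ almost surely under $\mathbf P_o$ as $R\downarrow0$. So (a) holds.

*Suppose (b) fails.* We have $w_{E\cap B(o,r)}\le\min\{\kappa(r),w_E\}$, so $W(E\cap B(o,r))\to0$ by dominated convergence. By Theorem 2,
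$$\mathbf P_o(T_E=0)\le u_{E\cap B(o,r)}(o)\to0 .$$
So (a) fails.

If moreover $E=\Omega\setminus U$, then $\tau>0$ almost surely under $\mathbf P_o$. Take a continuous $\varphi$ with $\varphi(o)=1$ and $0\le\varphi<1$ elsewhere. The Markov property gives
$$\mathbf E_o[H\varphi(Z_t);\,t<\tau]=\mathbf E_o[\varphi(Z_\tau);\,t<\tau<\infty].$$
If $o$ were regular, the left side would tend to $1$ as $t\downarrow0$. Then $Z_\tau=o$ almost surely, which contradicts Lemma 4(4). So (d) fails.

In class (I), $H\varphi$ is defined with the process that is not killed on $\partial D$. This process cannot return to $o$ either. Indeed, it would stay in $D$ from some rational time until the return, and Lemma 4(4) applies from that time. ∎

## 5. Verification for Hörmander operators

Fix a point $p$. After multiplying the vector fields by a cutoff equal to $1$ near $p$, we may assume that they are defined and compactly supported on $\mathbb R^n$.

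### Hypothesis (A)

At any point $x$ near $p$, some $X_j(x)$ with $0\le j\le q$ is nonzero, since otherwise all brackets would vanish at $x$. Put
$$\psi_x(y)=\begin{cases}|y-x|^2&\text{if }X_j(x)\ne0\text{ for some }j\ge1,\\ X_0(x)\cdot(y-x)&\text{otherwise.}\end{cases}$$
Then $\psi_x(x)=0$, $L\psi_x(x)>0$ and $L^*\psi_x(x)\ne0$.

For a suitable real number $b$, the function $h=1+b\psi_p$ satisfies $L^*h(p)<0$. Modify $h$ away from $p$ so that it is smooth, equals $1$ outside a compact set, and satisfies $\frac12\le h\le2$. Let $D$ be a ball around $p$ on whose closure the fields are unmodified, $L\psi_p>0$ and $L^*h<0$.

Take $m=h\,dx$. The adjoint of $L$ with respect to $m$ is
$$\hat Lf=h^{-1}L^*(hf)=\tfrac12\sum_{j\ge1}X_j^2f-X_0f+\sum_{j\ge1}a_jX_jf-\omega f,$$
where the $a_j$ are smooth and $\omega=-L^*h/h>0$ on $\overline D$. Both $L$ and $\hat L$ are hypoelliptic in $D$ by Hörmander's theorem [Hö].

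Let $Z$ and $\hat Z$ be their diffusions, killed on leaving $D$. The process $\hat Z$ is also killed at rate $\omega$. Both have bounded expected lifetime. For $Z$ this follows from Dynkin's formula applied to $\psi_p$, and for $\hat Z$ from $\min_{\overline D}\omega>0$.

*Duality.* On $\mathbb R^n$, the semigroup $P_t$ of $L$ and the Feynman–Kac semigroup $\hat P_t$ of $\hat L$ preserve $C_c^\infty$. Differentiating $s\mapsto\int P_sf_1\,\hat P_{t-s}f_2\,dm$ shows that they are adjoint in $L^2(m)$. Hence, for compact $K\subset D$, the operators
$$(1_KP_{t/2^k})^{2^k}1_K\qquad\text{and}\qquad(1_K\hat P_{t/2^k})^{2^k}1_K$$
are adjoint. Let $k\to\infty$ and then $K\uparrow D$. By path continuity, the killed semigroups are adjoint.

*Absolute continuity.* The expected occupation measure $\nu_x$ of $Z$ satisfies $\int Lf\,d\nu_x=-f(x)$ for $f\in C_c^\infty(D)$. By hypoellipticity it has a smooth density off $x$.

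To exclude an atom at $x$, take $f=\psi_x\,\chi((\cdot-x)/\varepsilon)$, where $\chi$ is a cutoff equal to $1$ near $0$. Then $Lf$ is bounded uniformly in $\varepsilon$. (In the second case of the definition of $\psi_x$, this uses that the second-order coefficients vanish quadratically at $x$.) The support of $Lf$ shrinks to $\{x\}$, while $f(x)=0$ and $Lf(x)$ is a fixed nonzero number. Hence $\nu_x(\{x\})=0$. The same argument applies to $\hat Z$.

*The kernel.* Two standard processes with adjoint, absolutely continuous resolvents have a common potential density $G$ that is excessive in the first variable and coexcessive in the second [BG, Theorem VI.1.4]. For a finite measure $\mu$ we have $G\mu\in L^1(m)$, and
$$\int G\mu\,\hat Lf\,dm=\int\hat G\hat Lf\,d\mu=-\int f\,d\mu,\qquad f\in C_c^\infty(D).\tag{5.1}$$
By hypoellipticity and (F), $G\mu$ is a smooth solution of $Lv=0$ on every open set not charged by $\mu$. Likewise, for $f\in C_c^\infty(D)$, the function $Gf$ is smooth and $LGf=-f$. Since $G1$ is bounded, $Gf$ is bounded and continuous for all $f\in C_c(D)$. The dual statements hold as well. This proves (A).

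### Hypothesis (H)

We use the scaling theorem of Nagel, Stein and Wainger [NSW], in the form given in [St, §§3.3, 3.5]. Give $X_0$ weight $2$ and the other fields weight $1$. The metric $d$ induces the Euclidean topology. Let $\mathbb B$ be the Euclidean unit ball.

> Given a compact neighbourhood of $p$ in $D$, there are $r_*>0$ and $\xi\in(0,1)$ with the following properties, for all $x$ in that neighbourhood and all $r\le r_*$. First, $|B(x,2r)|\le C|B(x,r)|$. Second, there is a smooth embedding $\Phi=\Phi_{x,r}:\mathbb B\to B(x,r)$ with $\Phi(0)=x$ and $B(x,\xi r)\subset\Phi(\frac12\mathbb B)$. Third, the pull-backs of $r^2X_0,rX_1,\dots,rX_q$ are bounded in every $C^k(\mathbb B)$ and satisfy Hörmander's condition uniformly in $x$ and $r$.

Uniformity means that at each point some $n$ brackets of bounded length have determinant bounded away from zero. We take $\Omega$ to be a $d$-ball around $p$, so small that the theorem applies to all balls used below.

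For a word $I$ of total weight $|I|$, let $X_I$ be the corresponding product of vector fields. The empty word gives the identity. Each coordinate derivative on $\mathbb B$ is a combination of brackets of the pulled-back fields, with coefficients uniformly bounded in every $C^k$. Therefore, for each $k$ there is $k'$ with
$$\|f\circ\Phi\|_{C^k(\mathbb B)}\le C\sum_{|I|\le k'}r^{|I|}\sup_{B(x,r)}|X_If|.$$
In particular, the pull-backs of $r^2L$ and $r^2\hat L$ have uniformly smooth coefficients and satisfy Hörmander's condition uniformly.

The constants in Hörmander's interior Sobolev estimates depend only on such bounds [Hö, St]. Together with the Sobolev embedding, these estimates give, for smooth $v$ and a fixed $k'$,
$$r^2|X_0v(x)|+r\sum_{j\ge1}|X_jv(x)|\le C\|v\|_{x,r},\qquad\|v\|_{x,r}:=\sup_{B(x,r)}|v|+\sum_{|I|\le k'}r^{2+|I|}\sup_{B(x,r)}|X_ILv|.$$
If $d(x,y)<r/2$, apply this with radius $r/2$ at each point of an almost minimizing path from $x$ to $y$, and integrate. We obtain
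$$|v(y)-v(x)|\le C_3\,\frac{d(x,y)}r\,\|v\|_{x,r},\qquad y\in B(x,r).\tag{5.2}$$
For $d(x,y)\ge r/2$ this holds trivially once $C_3\ge4$. The same estimate holds for $\hat L$. This proves (H) with $\alpha=1$.

### Hypothesis (C)

Transporting a fixed bump function by $\Phi_{x,r/\xi}$ gives $\eta_r\in C_c^\infty(B(x,r/\xi))$ with
$$0\le\eta_r\le1,\qquad \eta_r=1\text{ on }B(x,r),\qquad |X_I\eta_r|\le C_Ir^{-|I|}.$$
Taking $f=\eta_r$ in (5.1) and using volume doubling, we get
$$\operatorname{cap}B(x,r)\le C\,r^{-2}|B(x,r)|.\tag{5.3}$$

*Doubling.* Let $f=\eta_{\xi r/2}$. It is supported in $B(x,r/2)$, and $\int f\,dm\ge c|B(x,r)|$. Put $v=Gf$ and $T=\sup_Dv$. By the definition of capacity,
$$\operatorname{cap}B(x,r/2)\ge T^{-1}\int f\,dm.\tag{5.4}$$
By the strong Markov property, $v$ attains the value $T$ on the support of $f$. Since $Lv=-f$, applying (5.2) with radius $8C_3r$ gives
$$\operatorname{osc}_{B(x,r)}v\le\tfrac14T+C_4r^2 .$$

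If $T\ge4C_4r^2$, then $v\ge T/2$ on $B(x,r)$. Lemma 4(2) and (5.4) give
$$\operatorname{cap}B(x,r)\le2T^{-1}\int f\,dm\le2\operatorname{cap}B(x,r/2).$$
If $T<4C_4r^2$, then (5.4) and (5.3) give
$$\operatorname{cap}B(x,r/2)\ge c\,r^{-2}|B(x,r)|\ge c\operatorname{cap}B(x,r).$$

*Small balls.* The ball $B(x,r)$ has Euclidean diameter $O(r)$. For $n\ge3$, (5.3) therefore gives $\operatorname{cap}B(x,r)\to0$.

Suppose $n=2$ and $L$ is not elliptic at $x$. Choose a unit vector $e$ orthogonal to $X_1(x),\dots,X_q(x)$. Then $e\cdot X_j=O(r)$ on $B(x,r)$ for $j\ge1$, so $e\cdot(y-x)=O(r^2)$ for $y\in B(x,r)$. Hence $|B(x,r)|=O(r^3)$, and (5.3) applies again.

Finally, suppose $n=2$ and $L$ is elliptic at $x$. Then $G(x,\cdot)$ has the classical logarithmic pole, so
$$\operatorname{cap}B(x,r)\le\frac1{\inf_{B(x,r)}G(x,\cdot)}\to0.$$
This proves (C).

### Return to Lebesgue measure

The Green function of Section 1 is $G(x,y)h(y)$. Since $\frac12\le h\le2$, this change alters the kernel and the capacity by at most a factor $2$. By (2.2), changing the endpoints of $S(r,R)$ by bounded factors changes it by a bounded amount. So only the constants are affected, and Theorems 1–3 are proved in class (I).

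## 6. Verification for measurable coefficients

Let $m$ be Lebesgue measure. Write $z=(t,y)$, where $y=x$ in class (II) and $y=(x,v)$ in class (III). Put $Q=n$ and $Q=4n$ respectively. The distance $d(z,z')$ is comparable to
$$|t-t'|^{1/2}+|x-x'|\qquad\text{or}\qquad|t-t'|^{1/2}+|v-v'|+|x-x'-(t-t')v'|^{1/3},$$
and $|B(z,r)|=cr^{Q+2}$. Each class is invariant under the translations (Galilean in class (III)) and dilations attached to $d$.

We use two known facts. For class (II) they are the theorems of Nash, Moser and Aronson; see [Ar]. For class (III), the first is proved in [GIMV] and the second in [AIN].

1. Weak solutions of $Lu=0$ and of $L^*u=0$ satisfy interior $L^2$-to-$C^\alpha$ estimates, with constants depending only on $n$ and the ellipticity bounds.
2. There is a fundamental solution $G\ge0$, which represents the unique energy solutions of the Cauchy problems for $L$ and $L^*$. It vanishes for $t\le t'$. For $t>t'$ it satisfies the Chapman–Kolmogorov identity, has integral $1$ in $y$ and in $y'$, and obeys
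$$G(z,z')\le C(t-t')^{-Q/2}\exp\Big(-c\,\frac{d(z,z')^2}{t-t'}\Big).\tag{6.1}$$

By the first fact and (6.1), we may take $G$ continuous off the diagonal.

*Hypothesis (A).* The probability measures
$$P_s(z,\cdot)=\delta_{t-s}(dt')\,G(z,(t-s,y'))\,dy'$$
form a Feller semigroup. By (6.1),
$$P_s\big(z,B(z,\rho)^c\big)\le Ce^{-c\rho^2/s}.\tag{6.2}$$
So the associated process $Z$ has continuous paths. Its time coordinate decreases at unit speed, so $Z$ tends to infinity. Define $\hat Z$ in the same way from the adjoint kernel.

By Chapman–Kolmogorov, $P_sG(\cdot,z')(z)=G(z,z')1_{\{t-s>t'\}}$. Hence $G(\cdot,z')$ is excessive, and the dual statement follows in the same way. For $f\in C_c$, the function $Gf=\int_0^\infty P_sf\,ds$ is bounded and continuous, because the integrand vanishes outside an interval of bounded length. The same holds for $\hat Gf$.

*Hypothesis (H).* The potentials $G\mu$ and $\hat G\mu$ are weak solutions of the equation and of its adjoint off the support of $\mu$. So (H) is the first fact, translated and rescaled.

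*Hypothesis (C).* Since time runs at unit speed, $G1_{B(z,r)}\le2r^2$. Hence $\operatorname{cap}B(z,r)\ge cr^Q$. By (6.2), there is a constant $\Theta$ such that $G1_{B(z,\Theta r)}\ge r^2/2$ on $B(z,r)$. Lemma 4(2) then gives $\operatorname{cap}B(z,r)\le Cr^Q$.

This proves Theorems 1–3 in classes (II) and (III). ∎

## 7. Complements

### The stochastic solution is the Perron solution

We include this standard identification so that Theorem 1 can be read as a statement about the differential equation alone. Let $U\Subset D$ be open. In classes (II) and (III), "solution" means continuous weak solution.

First, the functions $Gf$ with $f\in C_c(D)$ are dense in $C(\partial U)$. In class (I), every $\psi\in C_c^\infty(D)$ equals $-GL\psi$. In the other classes, for $\psi\in C_c$, the functions $s^{-1}G(\psi-P_s\psi)$ converge uniformly to $\psi$ as $s\to0$, and the source can be truncated by (6.2).

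*The function $H\varphi$ is a solution in $U$.* Let $\varphi=Gf$ with $f\ge0$, and put $F=D\setminus U$. Hunt's switching identity [BG, Theorem VI.1.16] states that
$$\mathbf E_x\,G(Z_{T_F},y)=\hat{\mathbf E}_y\,G(x,\hat Z_{\hat T_F}).$$
Integrating against $f(y)\,m(dy)$ shows that $H\varphi=G\nu$ in $U$ for a finite measure $\nu$ on $F$. So $H\varphi$ is a solution. The general case follows by uniform approximation.

*Every solution $u$ in $U$ satisfies $u(x)=\mathbf E_xu(Z_{\tau_V})$ for open $V\Subset U$ and $x\in V$,* where $\tau_V$ is the exit time from $V$. In class (I) this is Dynkin's formula. In the other classes, take $\eta\in C_c^\infty(U)$ equal to $1$ near $\overline V$. Then
$$L(\eta u)=f_0+\operatorname{div}\mathbf f,$$
where the divergence is in the diffusive variables, and $f_0,\mathbf f\in L^2$ have compact support away from $\overline V$. Mollifying gives $f_k\in C_c^\infty$ that vanish on a fixed neighbourhood of $\overline V$. By the energy estimate, $-Gf_k\to\eta u$ in $L^2_{\rm loc}$. By interior regularity, the convergence is uniform on $\overline V$. Each $Gf_k$ has the mean value property in $V$, by the strong Markov property, so $u$ has it too.

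Now let $\underline P\varphi\le\overline P\varphi$ be the Perron envelopes, in any of the usual settings for Perron's method, such as [JKL] for class (II) or [Ko] for hypoelliptic evolution operators. They are solutions in $U$. Take $\varphi=Gf$ with $f\ge0$.

* The solution $H\varphi$ lies below $Gf$, so it belongs to the lower class. Hence $H\varphi\le\underline P\varphi$.
* The continuous supersolution $Gf$ belongs to the upper class, so $\overline P\varphi\le Gf$. The mean value property with $V\uparrow U$ then gives $\overline P\varphi\le H\varphi$.

Thus the three functions coincide. By linearity and density, they coincide for all $\varphi\in C(\partial U)$.

### Classical well-posedness

Theorem 1 turns the sufficient condition of [FH] into a characterization.

**Corollary 7.** *Let $U$ be bounded and open. Let $L$ be of class (I) and satisfy the parabolic Hörmander condition of [FH] near $\overline U$. Suppose that $\sup_U\mathbf E_x\tau<\infty$. Then the problem*
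$$Lu=-f\ \text{ in }U,\qquad u=\varphi\ \text{ on }\partial U$$
*has a solution $u\in C^2(U)\cap C(\overline U)$ for all bounded $f\in C^\infty(U)$ and all $\varphi\in C(\partial U)$ if and only if the series (c), formed with the complement of $U$, diverges at every boundary point. The solution is unique.*

*Proof.* By Dynkin's formula, any solution equals
$$H\varphi(x)+\mathbf E_x\int_0^\tau f(Z_t)\,dt.$$
This function is smooth and solves the equation in $U$ [FH, §6]. Necessity follows from Theorem 1 with $f=0$.

For sufficiency, it remains to show that $\mathbf E_x\tau\to0$ as $x\to o\in\partial U$. Take a continuous function $\eta$ with $1_{B(o,R)}\le\eta\le1_{B(o,2R)}$. Then
$$\mathbf E_x\tau\le G\eta(x)+\mathbf P_x(\tau\ge\sigma_R)\sup_U\mathbf E_y\tau .$$
By Theorem 3, $\limsup_{x\to o}\mathbf E_x\tau\le G\eta(o)$. This tends to $0$ as $R\to0$. ∎

### Wiener's test at infinity

**Corollary 8.** *In classes (II) and (III), let $E$ be any Borel set. The probability under $\mathbf P_o$ that $Z$ visits $E$ at arbitrarily large times is $1$ if $\int_0^1w_E(\lambda)\,d\lambda=\infty$, and $0$ otherwise.*

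*Proof.* The event is that $Z$ hits $E_\rho=E\setminus B(o,\rho)$ for every $\rho$. Recall that $\kappa(\rho)$ is comparable to $\rho^Q$.

If the integral diverges, it also diverges for $E_\rho$, since $w_{E_\rho}\ge w_E-\kappa(\rho)$. Theorem 3 with $R\to\infty$ gives $u_{E_\rho}(o)=1$.

If the integral converges, then (3.2) gives
$$W(E_\rho)\le\int_0^{C/\kappa(\rho)}w_E(\lambda)\,d\lambda\to0\qquad\text{as }\rho\to\infty.$$
Theorem 2 then gives $u_{E_\rho}(o)\to0$. ∎
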